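\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsa}{\lessapprox}

\begin{document}
\title[Blow-up for the 2D MHD equations with vertical dissipation]
{Finite time blow-up for the smoothly forced 2D MHD equations with unequal vertical viscosity and resistivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that diffusing every unknown in one direction does not always prevent singularities in a planar incompressible fluid. We consider the periodic 2D MHD equations with vertical viscosity $\nu>0$ and vertical resistivity $\eta>0$. Whenever $\nu\ne\eta$, there are forces, smooth in space and time for all $t\ge0$, under which the solution starting from rest becomes unbounded in finite time. In particular, the bound $\|v\|_{L^r}\le B\sqrt{r\log r}$ on the vertical velocity, which underlies the regularity theory for the Boussinesq equations with vertical dissipation, fails for every magnetic Prandtl number other than one. The proof uses very small oscillating shears to turn the difference $\nu-\eta$ into a negative horizontal diffusivity.
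\end{abstract}
\maketitle

\section{Introduction}

The Boussinesq and the magnetohydrodynamic (MHD) equations are two basic models of a planar incompressible fluid coupled to an active field. For both, a central question is how much dissipation is needed to keep solutions smooth. Cao and Wu \cite{CW13} proved that vertical viscosity together with vertical thermal diffusion suffices for the Boussinesq equations, whatever the ratio of the two coefficients (see also Li and Titi \cite{LT}). They controlled all derivatives by the vertical velocity $v$, and they controlled $v$ through
\begin{equation}\label{CWbd}
\|v(t)\|_{L^r}\le B(t)\sqrt{r\log r},\qquad 2\le r<\infty .
\end{equation}

This paper concerns the corresponding problem for the MHD equations,
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
\mathbf u_t+\mathbf u\cdot\nabla\mathbf u+\nabla p=\nu\,\mathbf u_{yy}+\mathbf b\cdot\nabla\mathbf b+\mathbf f,\\
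\mathbf b_t+\mathbf u\cdot\nabla\mathbf b=\eta\,\mathbf b_{yy}+\mathbf b\cdot\nabla\mathbf u+\mathbf h,\\
\nabla\cdot\mathbf u=\nabla\cdot\mathbf b=0,
\end{array}\right.
\end{equation}
where $(x,y)\in\T^2=(\mathbb R/2\pi\mathbb Z)^2$, $\mathbf u=(u,v)$ is the velocity, $\mathbf b=(b_1,b_2)$ the magnetic field, and $\mathbf f,\mathbf h$ are divergence-free forces.

Global regularity is classical when both equations carry a full Laplacian \cite{ST}. It was proved in \cite{CW11} when the viscosity and the resistivity act in perpendicular directions. The case \eqref{mhd} of a common direction is harder, and it is usually written with $x$ and $y$ exchanged. Cao, Regmi and Wu \cite{CRW} brought the method of \cite{CW13} to the unforced problem on $\mathbb R^2$ with $\nu=\eta$, and obtained \eqref{CWbd} and a regularity criterion. Paicu and Zhu \cite{PZ} treated small data. Very recently Li and Ye \cite{LY} solved the large-data problem left open in \cite{CRW}.

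The role of the condition $\nu=\eta$ is visible in the Els\"asser variables $Z^\pm=\mathbf u\pm\mathbf b$, which satisfy
\begin{equation}\label{els}
Z^\pm_t+Z^\mp\cdot\nabla Z^\pm+\nabla p=\alpha Z^\pm_{yy}+\beta Z^\mp_{yy}+F^\pm,
\qquad \alpha=\frac{\nu+\eta}2,\quad\beta=\frac{\nu-\eta}2,
\end{equation}
with $F^\pm=\mathbf f\pm\mathbf h$. The $L^r$ estimates of \cite{CRW} need $\beta=0$. Real conducting fluids have $\beta\ne0$, and the energy and enstrophy estimates are indifferent to the value of $\beta$. One might therefore expect the restriction to be technical. Our main result shows that, in the presence of smooth forces, it is not.

\begin{thm}\label{major}
Let $\nu>0$ and $\eta>0$ with $\nu\ne\eta$, and let $T>0$. There are divergence-free forces $\mathbf f,\mathbf h\in C^\infty(\T^2\times[0,\infty))$, vanishing for $t\ge T$, such that \eqref{mhd} with zero initial data has a smooth solution on $\T^2\times[0,T)$ which satisfies
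\[
\|v(t_n)\|_{L^\infty}\to\infty,\qquad \|b_2(t_n)\|_{L^\infty}\to\infty,\qquad
\|(\mathbf u,\mathbf b)(t_n)\|_{H^1}\to\infty
\]
along a sequence $t_n\uparrow T$. Moreover, for some $c>0$ and all large $r$,
\begin{equation}\label{lower}
\sup_{t<T}\|v(t)\|_{L^r}\ge\exp\big(c\,r^{20/21}\big).
\end{equation}
\end{thm}

Smooth solutions are unique, so this Cauchy problem has no global smooth solution. The energy and its total dissipation remain finite. The same flow is a singular solution of the 3D periodic MHD equations with dissipation $\nu(\pa_y^2+\pa_z^2)$ and $\eta(\pa_y^2+\pa_z^2)$. We know of no earlier blow-up result for \eqref{mhd} with both coefficients positive. We stress that the domain is periodic and that both equations are forced. The unforced problem with $\nu\ne\eta$ is not settled here.

We now describe the proof. Vertical shears $Z^\pm=(0,z^\pm(x))$ are steady states, and the dissipation does not see them. If a shear has width $w$, a horizontal displacement of size $w$ changes it completely. The force needed for such a displacement is small in every $C^k$, provided that its frequencies are $w^{-o(1)}$. We use this to shake $z^+$ and $z^-$ against each other, and to bend each of them slightly. In suitable units, the averaged effect on $z^+$ is
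\[
\pa_t z^+=\pa_x\big(\kappa^+z^+_x-G(c\,Gz^+_x)\big),\qquad
\kappa^+\sim\lambda^2,\quad c\sim\beta\lambda\,(z^-_x+\beta\lambda).
\]
Here $G$ selects a band of high frequencies and $\lambda$ is the amplitude of the bending of $z^+$. If $\beta\neq0$, a suitable $\lambda$ makes the diffusivity negative in the band. A very thin and very small seed in $z^+$ then grows exponentially at the expense of $z^-$.

Two features allow the seed to become much larger than $z^-$. The shaking averages out its direct action on $z^-$. In addition, the center of the shaking moves, so the energy is drawn from a wide region. The grown seed then takes over the role of $z^-$, and the process repeats in ever shorter times.

Building a singularity from layers, each amplifying the next, with the errors placed in a regular force, is the strategy of C\'ordoba and Mart\'inez-Zoroa \cite{CM}. It was carried out for the inviscid Boussinesq equations in \cite{CLM}, and with smooth forces by Alp\"oge and Buckmaster \cite{AB}. We also use classical averaging \cite{BM}, and our effective diffusivity is computed as in Taylor dispersion \cite{Ta}. That unequal diffusivities can destabilize a flow is familiar from double-diffusive convection \cite{St}. What is new here is the amplifier for \eqref{mhd} and its control at large amplitude.

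Section \ref{tools} fixes the parameters and collects some tools. Section \ref{cycle} computes the effect of one cycle of shaking. Section \ref{proof} proves Theorem \ref{major}. Two linear estimates are proved in the appendices.

\section{Parameters, norms and other tools}\label{tools}

The construction consists of stages $n\ge n_0$, with $n_0$ large. At stage $n$ we use
\begin{gather*}
M=M_n=2^{n^{20}},\qquad \rho=\rho_n=M^{-1/1000},\qquad w_{n+1}=\rho_nw_n\quad(w_1=1),\\
\Lambda=\Lambda_n=n^{22},\qquad V=V_n=n^{12},\qquad \eps=\eps_n=e^{-n^{15}},\\
a=M_{n+1}V_{n+1}/M_n,\qquad \delta=\rho^{10},\qquad J=\lfloor\rho^{-1/2}\rfloor,\qquad d=J\delta^2 .
\end{gather*}
Thus $\log a\asymp n^{19}$, $\log(1/\rho)\asymp n^{20}$ and $\log(1/w_n)\asymp n^{21}$. Constants $C$, $c$, $C_k$ never depend on $n$. We write
\[
A\lsa B\qquad\mbox{for}\qquad A\le Ce^{Cn^{19}}B .
\]
The hidden factor absorbs powers of $a$, $\Lambda$ and $e^{V}$, and it is $\rho^{-o(1)}$.

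At stage $n$ we work in the variables
\[
X=\frac{x}{w_{n+1}},\qquad Y=My,\qquad \tau=M^2t,\qquad Z^\pm=\big(M^2w_{n+1}\mathsf u^\pm,\,M\mathsf v^\pm\big).
\]
All functions have period $2\pi/w_{n+1}$ in $X$ and $2\pi$ in $Y$. We denote the $X$-average of $f$ by $[f]$ and its $Y$-average by $\langle f\rangle$. We put
\[
f^\circ=f-[f],\qquad\tilde f=f-\langle f\rangle,\qquad T_lf(X)=f(X+l).
\]
Unless stated otherwise, the spectrum of $f$ is its set of $X$-frequencies $\xi$. The operator $S_\theta$ is the rescaling of a fixed smooth even multiplier, equal to $1$ for $|\xi|\le\theta$ and to $0$ for $|\xi|\ge2\theta$. For $p\in\{1,\infty\}$ and $r\in\{1,\Lambda\}$ we use the analytic norms
\[
\|f\|_{p,r}=\sum_{j\ge0}\frac{r^j}{j!}\|\pa_X^jf\|_{L^p},\qquad \|f\|_p=\|f\|_{p,1}.
\]

\begin{lemma}\label{basic}
The following estimates hold.
\begin{enumerate}
\item $\|fg\|_{p,r}\le\|f\|_{\infty,r}\|g\|_{p,r}$. If $[f]=0$, then $\|f\|_{\infty,r}\le\|f_X\|_{1,r}$.
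\item If $f$ has spectrum in $|\xi|\le\theta$, then $\|f_X\|_{p,r}\le\theta\|f\|_{p,r}$.
\item If $\theta r\ge\Lambda$, then $\|\pa_X^j(1-S_\theta)f\|_{L^\infty}\le C_je^{-c\Lambda}\|f\|_{1,r}$.
\item $\|k*(gf)-g\,(k*f)\|_{p,r}\le\|sk(s)\|_{L^1(\mathbb R)}\|g_X\|_{\infty,r}\|f\|_{p,r}$.
\item $\big\|\sum_{l=1}^Jg_l\,T_{-l}f\big\|_\infty\le(\|f\|_1+\|f_X\|_1)\max_l\|g_l\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is Bernstein's inequality. Parts (1) and (4) follow from the Leibniz rule and the fundamental theorem of calculus. For (5), use in addition $\sum_{l=1}^J|f(X-l)|\le\|f\|_{L^1}+\|f_X\|_{L^1}$. For (3), a function $g$ with spectrum in $|\xi|\ge\theta$ satisfies $\|g\|_{L^1}\le C\theta^{-1}\|g_X\|_{L^1}$. Apply this $\lfloor c\Lambda\rfloor$ times, with $c$ small.
\end{proof}

We fix three functions on $\mathbb R$.
\begin{itemize}
\item $m$ is an even probability density with spectrum in $[-1,1]$, such that $m\asymp(1+s^2)^{-2}$ and $|m'|\le Cm$. One obtains it by convolving $(1+s^2)^{-2}$ with the square of a real even Schwartz function with spectrum in $[-\frac12,\frac12]$.
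\item $g$ is the kernel of the multiplier $G=\psi(\xi)(1+\xi^{-2})^{1/2}$. Here $\psi$ is smooth and even, $0\le\psi\le1$, $\psi=1$ for $7\le|\xi|\le8$, and $\psi$ is supported in $6\le|\xi|\le9$.
\item $\Phi\ne0$ is a real odd Schwartz function such that the Fourier transform of $\Phi'$ is nonnegative and supported in $7\le|\xi|\le8$. We put $\Phi_w(x)=\sum_{k\in\mathbb Z}\Phi((x+2\pi k)/w)$ and $C_\Phi=2\|\Phi'\|_1$.
\end{itemize}
Let $\Psi f$ be the primitive of $f^\circ$ normalized by $(m*\Psi f)(0)=0$. Then
\begin{equation}\label{Psi}
\|\Psi f\|_{\infty,r}\le C\|f\|_{1,r},\qquad (m*\Psi f)(X)=\int_0^X(m*f)^\circ .
\end{equation}

Any smooth divergence-free pair $Z^\pm$ solves \eqref{els} if we define $p$ by $-\Delta p=\pa_iZ_j^+\pa_jZ_i^-$ and let $F^\pm$ be the residual. These forces are divergence free.

We call a function at stage $n$ \emph{negligible} if, for every $k$, its $C^k$ norm in $(x,y,t)$ is at most $C_ke^{-cn^{21}}$. We call it \emph{exponentially small} if its $C^k$ norms in $(X,Y,\tau)$ are at most $M^{C_k}e^{-c\Lambda}$. Exponentially small functions are negligible. So are functions whose $C^k$ norms in $(x,y,t)$ are at most $w_{n+1}M^{C_k}$.

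\begin{lemma}\label{force}
Assume that $F_2^\pm$ are negligible, and that the $C^k$ norms of $\mathsf u^\pm,\mathsf v^\pm$ in $(X,Y,\tau)$ are at most $M^{C_k}$. Then $F^\pm$ are negligible.
\end{lemma}

\begin{proof}
Since $\pa_xF_1^\pm=-\pa_yF_2^\pm$, only $[F_1^\pm]$ has to be estimated. It equals
\[
\pa_t[Z_1^\pm]+\pa_y[Z_2^\mp Z_1^\pm]-\pa_y^2[\alpha Z_1^\pm+\beta Z_1^\mp].
\]
This does not depend on $x$, and each term contains the factor $w_{n+1}$.
\end{proof}

A \emph{state} is a pair $z=(z^+,z^-)$ of functions of $X$ with zero average. A real state defines the steady solution $Z^\pm=(0,Mz^\pm)$. We say that $z$ can be \emph{joined} to $z'$ if there is a smooth solution, with negligible force, which equals the first steady solution near the initial time and the second near the final time.

\section{The mean effect of an oscillating shear}\label{cycle}

Given displacements $\sigma^\pm(Y,\tau)$ and profiles $q^\pm(X,Y,\tau)$, we define divergence-free fields by
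\begin{equation}\label{ansatz}
\mathsf v^\pm=(q^\pm)^\circ(X-\sigma^\pm,Y,\tau),\qquad
\mathsf u^\pm=\sigma^\mp_\tau-\pa_Y\big\{(\Psi q^\pm)(X-\sigma^\pm,Y,\tau)\big\}.
\end{equation}
The pressure is $p=M^2P$, where
\begin{equation}\label{press}
-\big((Mw_{n+1})^{-2}\pa_X^2+\pa_Y^2\big)P=2\mathsf v^+_Y\mathsf v^-_Y+\mathsf u^+_Y\mathsf v^-_X+\mathsf u^-_Y\mathsf v^+_X .
\end{equation}
Let $D^\pm=\pa_Y-\sigma_Y^\pm\pa_X$ and $\{A,B\}=A_XB_Y-A_YB_X$. In the equation with sign $\pm$, the subscript $\sharp$ denotes evaluation at $X+\sigma^\pm-\sigma^\mp$. Put
\[
\mathcal N^\pm(q)=(D^\pm)^2(\alpha q^\pm+\beta q^\mp_\sharp)-\big\{(\Psi q^\mp)_\sharp,(q^\pm)^\circ\big\}.
\]
In the vertical component of \eqref{els} the terms $\sigma^\pm_\tau q^\pm_X$ cancel, and the bracket is invariant under shears. Hence
\begin{equation}\label{F2}
\begin{split}
M^{-3}F_2^\pm(X+\sigma^\pm)={}&q^\pm_\tau-\mathcal N^\pm(q)+P_Y(X+\sigma^\pm)\\
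&-[q^\pm]_\tau+[\alpha q^\pm+\beta q^\mp]_{YY}.
\end{split}
\end{equation}
Integration by parts in $Y$ gives
\begin{equation}\label{mean}
\langle\mathcal N^\pm(q)\rangle=\pa_X\Big\langle\pa_Y\big((\Psi q^\mp)_\sharp\big)\,(\tilde q^\pm)^\circ-\sigma^\pm_YD^\pm(\alpha q^\pm+\beta q_\sharp^\mp)\Big\rangle .
\end{equation}

We use the displacements
\[
\sigma^+=\delta\phi^+\sin Y,\qquad\sigma^-=-s+\delta\phi^-\cos Y,
\]
where $(s,\phi^+,\phi^-)$ oscillates rapidly in time. A \emph{cycle} consists of $J$ steps $l=1,\dots,J$, each parametrized by $0\le\tau\le\Lambda+1$. Let $\chi$ be the indicator function of $\tau\le1$. In step $l$ the time distribution of $(s,\phi^+,\phi^-)$ will approximate the law of
\begin{equation}\label{law}
s=l+s',\qquad\phi^+=\chi\lambda\frac{g(s')}{m(s')},\qquad\phi^-=\chi\Big(-\frac{g'(s')}{m(s')}+K\iota\Big).
\end{equation}
Here $s'$ has density $m$, $\iota=\pm1$ is an independent fair sign, $\lambda\in[-1,1]$ is a parameter, and $K$ is a large constant fixed in Section \ref{proof}. We write $\E$ for the expectation. Then $\E\phi^\pm=0$. We define $\kappa^\pm=\frac\alpha2\E(\phi^\pm)^2$ with $\chi=1$, so that
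\begin{equation}\label{kap}
\kappa^+=\tfrac12\alpha N_0\lambda^2,\qquad N_0=\int\frac{g^2}{m}\ge\Big(\int|g|\Big)^2>1,\qquad\kappa^-\ge\tfrac12\alpha K^2 .
\end{equation}

Let $z$ be a state and let $\mu^\pm f=T_{\pm l}(m*f)$. Insert $q=z+\delta U$ in $q_\tau=\E\mathcal N(q)$. The terms of first order in $\delta$ give the linear system
\begin{equation}\label{lin}
U^\pm_\tau=\alpha U^\pm_{YY}+\beta\mu^\pm U^\mp_{YY}-(\mu^\pm z^\mp)(U^\pm)^\circ_Y+A^\pm_Yz^\pm_X+Q^\pm,\qquad U|_{\tau=0}=0,
\end{equation}
where
\begin{align*}
A^+&=\mu^+\Psi U^-+\chi T_lG(\lambda z^-\sin Y-z^-_X\cos Y),& Q^+&=\beta\chi\,T_lGz^-_{XX}\cos Y,\\
A^-&=\mu^-\Psi U^+-\chi T_{-l}G(z^+_X\cos Y+\lambda z^+\sin Y),& Q^-&=\beta\lambda\chi\,T_{-l}Gz^+_X\sin Y.
\end{align*}
The solution $U$ contains only the modes $e^{\pm iY}$. The terms of second order in the expectation of \eqref{mean} are $\delta^2\pa_X(\chi\kappa^\pm z_X^\pm+I_l^\pm)$, where
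\begin{equation}\label{flux}
\begin{split}
I_l^+&=\langle A_Y^+(U^+)^\circ\rangle-\beta\lambda\chi\,T_lG\langle U_Y^-\cos Y\rangle,\\
I_l^-&=\langle A_Y^-(U^-)^\circ\rangle-\beta\chi\,T_{-l}G\langle U^+_{XY}\sin Y\rangle .
\end{split}
\end{equation}
We have used $\E\phi^\pm=0$ and $\langle\sin Y\cos Y\rangle=0$. The mean flux of a cycle is
\[
\mathcal I^\pm(z)=\frac1J\sum_{l=1}^J\int_0^\Lambda I_l^\pm\,d\tau .
\]

We call a state, possibly complex, \emph{$r$-admissible} if it has spectrum in $|\xi|\le2\Lambda$ and
\begin{equation}\label{adm}
\begin{gathered}
\|(z^--R)_X\|_{1,r}+\|S_3z^+_X\|_{1,r}\le\eps^{1/2},\\
\|z^-_X\|_{\infty,r}\le\rho^{3/4},\qquad\|z^+_X\|_{1,r}\le2C_\Phi a .
\end{gathered}
\end{equation}
Here $R$ is the periodization of $V(e^{\theta\pa^2}\Phi)(\rho X)$ for some $\theta\in[0,1]$. The two results of this section justify the expansion above and evaluate the flux.

\begin{prop}\label{p1}
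There is a map $\mathcal E$ from $1$-admissible states to states with spectrum in $|\xi|\le2\Lambda$, holomorphic on complex lines and real on real states, with the following properties. If $z$ is $r$-admissible, $r\in\{1,\Lambda\}$, then
\begin{equation}\label{err}
\|\pa_X\mathcal E(z)\|_{1,r}\le d\rho^6 .
\end{equation}
If $z$ is also real, it can be joined, in $\tau$-time $J(\Lambda+1)$, to any real state which differs by an exponentially small function from
\begin{equation}\label{map}
e^{d\kappa^\pm\pa_X^2}z^\pm+d\,\pa_XS_\Lambda\mathcal I^\pm(z)+\mathcal E^\pm(z).
\end{equation}
\end{prop}

For a state $W$ with spectrum in $|\xi|\le2\Lambda$, we put
\[
N(W)=\max\Big\{\frac{\|W^+_X\|_1}{C_\Phi a},\ \frac{\|S_3W^+_X\|_1}{\rho^{1/8}},\ \frac{\|W^-_X\|_\infty}{\rho^{5/4}},\ \frac{\|W^-_X\|_1}{\rho^{15/16}}\Big\}.
\]
We also set $\Gamma=\int_0^1\int_0^\tau e^{-\alpha t}\,dt\,d\tau$, so that $0<\Gamma<1/\alpha$.

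\begin{prop}\label{p2}
Let $z=\bar z+W$ be $1$-admissible, with $\bar z$ and $W$ real and $N=N(W)\le1$. Assume that $\bar z$ has spectrum in $|\xi|\le2$ and that
\begin{equation}\label{slow}
\|\bar z^+\|_\infty\le C\eps,\qquad\|\bar z^\pm_X\|_\infty+|\lambda|\lsa\rho,\qquad\|\bar z^-_{XX}\|_\infty\lsa\rho^2 .
\end{equation}
Let $\mathsf c=\frac12\Gamma\beta\lambda(\bar z^-_X+\beta\lambda)$. Then
\[
\mathcal I^+(z)=-G(\mathsf c\,GW_X^+)+Ge_1+e_2,\qquad\mathcal I^-(z)=f_1+Gf_2,
\]
where
\begin{gather*}
\|e_1\|_1\le C\eps^2\|\mathsf c\|_\infty\|W_X^+\|_1,\qquad\|e_2\|_1\lsa\rho^{35/16}N,\\
\|f_1\|_\infty\lsa\rho^{3/2}N,\qquad\|f_1\|_1\lsa\rho N,\qquad\|f_2\|_p\le C_*\|W_X^-\|_p\quad(p=1,\infty).
\end{gather*}
The constant $C_*$ does not depend on $K$.
\end{prop}

Both proofs rely on the decay of solutions to the homogeneous part of \eqref{lin}. Let $L$ be the operator on the right of \eqref{lin} with $\chi=0$. It acts separately on each mode $e^{ikY}$, it vanishes for $k=0$, and it loses no $X$-derivative. The following lemma is proved in Appendix \ref{appA}.

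\begin{lemma}\label{decay}
Let $z$ be $r$-admissible, and put
\[
\|U\|_*=\|S_1U^+\|_{1,r}+\rho^{1/2}\|U^+\|_{1,r}+\|U^-\|_{1,r}.
\]
Then $\|e^{\tau L}U\|_*\le Ce^{CV}e^{-c\tau}\|U\|_*$ on each mode $k\ne0$, uniformly in $k$ and $l$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p1}]
\emph{Step 1: the displacements.} Let $N_1=\lceil\delta^{-4}\rceil$, and let $s_1',\dots,s'_{N_1}$ be the quantiles of $m$ at the levels $(i-\frac12)/N_1$. Then $|s_i'|\le CN_1^{1/3}$. The average of a $1$-Lipschitz function over these points differs from its $m$-integral by at most $CN_1^{-2/3}\le\delta^2$.

Divide each unit of time into $\lceil\delta^{-2}\rceil$ equal periods, and each period into $2N_1$ equal intervals, one for each pair $(s_i',\iota)$. On such an interval let $(s,\phi^+,\phi^-)$ be the value \eqref{law} multiplied by a smooth cutoff. The cutoff vanishes near the endpoints and equals $1$ outside a fraction $\delta^2$ of the interval. The first derivatives of $(s,\phi^+,\phi^-)$ are at most $M$, and the derivatives of order $k$ are at most $M^{C_k}$.

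\emph{Step 2: a truncated equation.} For pairs $\zeta=\sum_{|k|\le\Lambda}\zeta_k(X)e^{ikY}$ with $[\zeta_0]=0$, we use the norm
\[
\|\zeta\|=\|\pa_X\zeta_0\|_{1,r}+\sum_{k\ne0}e^{|k|}\|\zeta_k\|_{1,r}.
\]
Let $\mathsf P$ be $S_{10\Lambda}$ followed by the restriction to $|k|\le\Lambda$. Put
\[
q=z+\mathsf P\zeta,\qquad\vartheta=\delta\chi+\|\tilde\zeta\|,
\]
and suppose that $\|\zeta\|\le1$.

After the chain rule is applied, every term of $\mathcal N(q)$ contains a derivative of $q$, which we place in $L^1$. The remaining factors are $q^\circ$, $\Psi q_Y$ and $Y$-derivatives of $\sigma^\pm$, which we place in $L^\infty$. Every term vanishes when $\phi^\pm=0$ and $\tilde q=0$. The operation $\sharp$ is a translation composed with a Taylor series in $\delta$, which converges by Lemma \ref{basic}(2). Therefore
\begin{equation}\label{Nbd}
\sum_{k\in\mathbb Z}e^{|k|}\|\mathcal N(q)_k\|_{1,r}\lsa\vartheta .
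\end{equation}
The same bound holds for $\pa_s\mathcal N(q)$. The derivatives of $\mathcal N(q)$ of order at most three with respect to $(\zeta,\delta\phi^\pm)$ are $\lsa1$.

Let $P$ be given by \eqref{ansatz} and \eqref{press}. Put $P^{\rm lo}=S_{M^{10}w_{n+1}}P$ and $\mathfrak p^\pm=(P-P^{\rm lo})_Y(X+\sigma^\pm)$. On the high frequencies, the inverse of the operator in \eqref{press} has $L^1$ norm at most $CM^{-18}$ on each mode. Indeed, $\xi^{-2}(1-S_\theta)$ has norm at most $C\theta^{-2}$, and $\xi^2/(\xi^2+\omega^2)$ has norm at most $2$ for every real $\omega$. The right side of \eqref{press} and its $Y$-derivative are estimated as in \eqref{Nbd}, with one extra factor $M$ from $\sigma_{\tau Y}$. Thus $\mathfrak p$ is $\lsa M^{-17}\vartheta\le\delta^2\vartheta$ in the norm of \eqref{Nbd}.

In step $l$ we solve the ordinary differential equation
\begin{equation}\label{ode}
\zeta_\tau=L\zeta+\mathsf P\big(\mathcal N(z+\mathsf P\zeta)-L\mathsf P\zeta\big)-\mathsf P\mathfrak p=:\mathcal F(\tau,\zeta)-\mathsf P\mathfrak p .
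\end{equation}
It preserves $[\zeta_0]=0$ by \eqref{mean}. In the first step $\zeta(0)=0$. In each later step $\zeta(0)$ is the value of $\langle\zeta(\Lambda)\rangle$ from the previous step. We assume for now that $\|\zeta(0)\|\le\delta$.

\emph{Step 3: averaging.} Let $\mathcal F_{\rm av}$ be the average of $\mathcal F$ over the current period, and let $\tau_0$ be the beginning of that period. Put
\[
\hat\zeta(\tau)=\zeta(\tau)-\int_{\tau_0}^\tau(\mathcal F-\mathcal F_{\rm av})(\tau',\zeta(\tau))\,d\tau'.
\]
This function is continuous and equals $\zeta$ at integer times. By Steps 1 and 2,
\[
\|\hat\zeta-\zeta\|\lsa\delta^2\vartheta,\qquad\|\hat\zeta_\tau-\E\mathcal F(\zeta)\|\lsa\delta^2\vartheta .
\]
Let $\mathfrak f$ be the inhomogeneous term in \eqref{lin}, and note that $\mathsf P\mathfrak f=\mathfrak f$. Taylor's formula gives
\[
\|\E\mathcal F(\zeta)-L\zeta-\delta\mathfrak f\|\lsa(\delta+\|\zeta\|)\vartheta .
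\]
On the modes $k\ne0$, Lemma \ref{decay} gives $\|e^{\tau L}\|\lsa\rho^{-1/2}e^{-c\tau}$. As long as $\|\zeta\|\le\delta/\rho$, Duhamel's formula therefore yields
\begin{equation}\label{zt}
\|\tilde\zeta\|\lsa\delta\rho^{-1/2}e^{-c\tau/2},\qquad\|\tilde\zeta-\delta U\|\lsa\delta^2\rho^{-2}.
\end{equation}

The flux in \eqref{mean} vanishes to second order in $(\tilde q,\delta\phi^\pm)$. Inserting \eqref{zt}, we obtain
\begin{equation}\label{incr}
\Big\|\langle\hat\zeta^\pm\rangle_\tau-\delta^2\mathsf P\pa_X\big(\chi\kappa^\pm z^\pm_X+I_l^\pm[\mathsf PU]\big)\Big\|\lsa\delta^3\rho^{-3}=\delta^2\rho^7,
\end{equation}
where $I_l[\mathsf PU]$ is \eqref{flux} with $\mathsf PU$ in place of $U$. In particular $\langle\zeta\rangle$ changes by $\lsa\delta^2/\rho$ in one step. Since $J\delta^2/\rho\le\delta\rho^8$, the assumptions $\|\zeta(0)\|\le\delta$ and $\|\zeta\|\le\delta/\rho$ hold throughout the cycle.

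Integrate the expression inside the norm in \eqref{incr} over $[0,\Lambda]$, sum over $l$ and apply $S_\Lambda$. Then add $(1+d\kappa^\pm\pa_X^2-e^{d\kappa^\pm\pa_X^2})z^\pm$, whose norm is $\lsa d^2$. We define $\mathcal E^\pm(z)$ to be the result. It satisfies \eqref{err} and does not depend on $r$. It is holomorphic because \eqref{ode} is polynomial in $(z,\zeta)$. By Lemma \ref{basic}(3), the final state $z+\mathsf P\langle\zeta(\Lambda)\rangle$ differs from \eqref{map} by an exponentially small function.

\emph{Step 4: the force.} Let $z$ be real and use $q=z+\mathsf P\zeta$ in \eqref{ansatz}. Differentiating \eqref{ode} shows that $\|\pa_\tau^k\zeta\|\le M^{C_k}$. This gives the bounds on $\mathsf u^\pm,\mathsf v^\pm$ required in Lemma \ref{force}. Next,
\[
q_\tau-\mathcal N(q)+\mathfrak p=\mathsf PL\zeta-\mathsf P^2L\mathsf P\zeta+(\mathsf P^2-1)(\mathcal N(q)-\mathfrak p)
\]
is exponentially small, by Lemma \ref{basic}(3) and the weight $e^{|k|}$.

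The remaining terms of \eqref{F2} come from $[q^\pm]$ and $P_Y^{\rm lo}$. Their $x$-frequencies are at most $2M^{10}$. Their Fourier coefficients carry a factor $w_{n+1}$, because they are $X$-averages of functions with bounded $L^1$ norms. Here we use that the symbol of the operator in \eqref{press} is at least $1$ for $k\neq0$. Hence their $C^k$ norms in $(x,y,t)$ are at most $w_{n+1}M^{C_k}$. By Lemma \ref{force}, the force is negligible.

Finally, on $\Lambda\le\tau\le\Lambda+1$, the function $q$ differs from $z+\mathsf P\langle\zeta(\Lambda)\rangle$ by an exponentially small function, by \eqref{zt} and \eqref{ode}. There we interpolate smoothly from $q$ to this state, or to the prescribed final state in the last step. This changes the force by a negligible function. The displacements vanish near integer times, so the steps fit together smoothly.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
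Fix $l$ and let $0\le\tau\le\Lambda$. Norms are summed over the modes $k=\pm1$. Note that $G\bar z=0$ and $\|z^+_X\|_1\lsa1$. Put
\[
B=\mu^-z^+=B_0+B_1,\qquad B_0=\mu^-\bar z^+,\qquad B_1=\mu^-W^+ .
\]
Then $\|B\|_\infty\le C\eps$ and $\|B_1\|_\infty\le\rho^{1/8}$. We approximate $U$ by $(0,\hat U)$, where
\[
\hat U_\tau=\alpha\hat U_{YY}-B\hat U_Y+\chi H\sin Y,\qquad H=(\bar z^-_X+\beta\lambda)\,T_{-l}GW_X^+ .
\]
Explicitly,
\begin{equation}\label{Uhat}
\hat U=H\int_0^\tau\chi(\tau-t)e^{-\alpha t}\sin(Y-Bt)\,dt,\qquad\|\hat U\|_1\lsa\rho N .
\end{equation}

We first bound the low frequencies of $\hat U$. We have $\|e^{\pm iB_1t}-1\mp iB_1t\|_\infty\lsa\rho^{1/4}$, and $(1\pm iB_1t)T_{-l}GW^+_X$ has spectrum in $|\xi|\ge5$. The remaining factor $\Theta=e^{\pm iB_0t}(\bar z_X^-+\beta\lambda)$ satisfies $\|\Theta_X\|_\infty\lsa\rho^2$. By Lemma \ref{basic}(4),
\begin{equation}\label{lowU}
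\|S_1\hat U\|_1\lsa\rho^{5/4}N .
\end{equation}

The difference $U-(0,\hat U)$ solves the equation with operator $L$ and with the sources
\[
\beta\mu^+\hat U_{YY}+z_X^+\pa_Y\big(\mu^+\Psi\hat U+\chi T_lG(\lambda W^-\sin Y-W_X^-\cos Y)\big)+Q^+
\]
in the first component, and
\[
B[\hat U]_Y+\chi W_X^-\,T_{-l}GW_X^+\sin Y-\chi\lambda z_X^-\,T_{-l}GW^+\cos Y
\]
in the second. By \eqref{Psi} and \eqref{lowU}, every term except $Q^+$ is $\lsa\rho^{5/4}N$ in $\|\cdot\|_1$. Moreover $S_1Q^+=0$ and $\|Q^+\|_p\le C\|W_X^-\|_p$. Lemma \ref{decay} now gives
\begin{equation}\label{Uerr}
\|S_1U^+\|_1+\|U^--\hat U\|_1\lsa\rho^{5/4}N .
\end{equation}
Consequently
\begin{equation}\label{Abd}
\|A^+_Y\|_\infty\lsa\rho^{5/4}N,\qquad\|A_Y^--\chi T_{-l}GW_X^+\sin Y\|_\infty\lsa\rho N .
\end{equation}

Next we regard each equation of \eqref{lin} as a scalar equation with the sources
\begin{equation}\label{src}
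\beta\mu^\pm U^\mp_{YY},\qquad(\mu^\pm z^\mp)[U^\pm]_Y,\qquad A^\pm_Yz_X^\pm,\qquad Q^\pm .
\end{equation}
On the mode $k$ its propagator is multiplication by $\exp(-\alpha t-ikt\,\mu^\pm z^\mp)$. For $t\le\Lambda$ this function has $\|\cdot\|_\infty$ norm at most $2$, since $\mu^\pm z^\mp$ is real and $\|\mu^\pm z_X^\mp\|_\infty\lsa\rho^{1/8}$. It follows that
\begin{equation}\label{Ubd}
\|U^+\|_1\lsa\rho^{15/16}N,\qquad\|U^-\|_1+\|U^-\|_\infty\lsa\rho N .
\end{equation}

We can now evaluate $\mathcal I^+$. By \eqref{Abd} and \eqref{Ubd}, the first term of $I_l^+$ is $\lsa\rho^{35/16}N$ in $\|\cdot\|_1$. In the second term we replace $U^-$ by $\hat U$, and then $T_l\bar z_X^-$ by $\bar z_X^-$. By \eqref{Uerr}, \eqref{slow} and $l\le\rho^{-1/2}$, the total error is $\lsa\rho^{9/4}N$. By \eqref{Uhat}, the time integral of what remains is
\[
-G\Big(\frac{\Gamma(T_lB)}\Gamma\,\mathsf c\,GW_X^+\Big),\qquad
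\Gamma(b)=\int_0^1\!\!\int_0^\tau e^{-\alpha t}\cos(bt)\,dt\,d\tau .
\]
Since $\|\Gamma(T_lB)-\Gamma\|_\infty\le C\eps^2$, the formula for $\mathcal I^+$ follows.

It remains to treat $\mathcal I^-$. The first term of $I_l^-$ is $\lsa\rho N$ in $\|\cdot\|_1$. Its average over $l$ is $\lsa J^{-1}\rho N+\rho^2N\lsa\rho^{3/2}N$ in $\|\cdot\|_\infty$, by \eqref{Abd}, \eqref{Ubd} and Lemma \ref{basic}(5). This is the reason for moving the center $l$.

In the second term of $I_l^-$ we split $U^+$ according to the four sources \eqref{src}. The first three contributions are $\lsa\rho^{5/4}N$ in $\|\cdot\|_1$. In $\|\cdot\|_\infty$ they are estimated as follows.
\begin{itemize}
\item Since $G\mu^+=0$ and $\|z_X^-\|_\infty\lsa\rho$, the first is $\lsa\rho^{9/4}N$ by Lemma \ref{basic}(4).
\item The second is $\lsa w_{n+1}N$.
\item In the third, the part containing $\bar z_X^+$ is $\lsa\rho^{9/4}N$. The part containing $W_X^+$ has average over $l$ of size $\lsa J^{-1}\rho^{5/4}N$, by Lemma \ref{basic}(5).
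\end{itemize}
We put all these terms in $f_1$. The contribution of $Q^+$ has the form $G\pa_Xf$ with $\|f\|_p\le C\|W_X^-\|_p$, and hence the form $Gf_2$. The constant is independent of $K$, because $K$ appears in neither \eqref{lin} nor \eqref{flux}.
\end{proof}

\section{Proof of Theorem \ref{major}}\label{proof}

We say that a real steady shear $Z^\pm=(0,Z_2^\pm(x))$ with zero average is \emph{of type $n$} if its $x$-frequencies are at most $2\Lambda_n/w_n$ and, possibly after exchanging the two signs,
\begin{equation}\label{type}
\|\pa_x(Z_2^--M_nV_n\Phi_{w_n})\|_{L^1(\T)}+\|\pa_xZ_2^+\|_{L^1(\T)}\le M_n\eps_n .
\end{equation}
The following proposition describes one stage of the construction.

\begin{prop}\label{stage}
For $n\ge n_0$, every shear of type $n$ can be joined to a shear of type $n+1$ in a $t$-interval of length at most $1/M_n$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{major}]
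Increase $n_0$ so that $\sum_{n\ge n_0}M_n^{-1}<T$. Start from $Z_2^+=0$ and $Z_2^-=M_{n_0}V_{n_0}\Phi_{w_{n_0}}$, and apply Proposition \ref{stage} repeatedly. Place the stages on consecutive intervals $[t_n,t_{n+1}]$ with $t_n\uparrow T$. Then $t_{n_0}>0$. On $[0,t_{n_0}]$, multiply the starting shear by a smooth function of time which is $0$ near $t=0$ and $1$ near $t=t_{n_0}$.

We obtain a smooth solution of \eqref{els} on $[0,T)$ with zero data. On $[t_n,t_{n+1}]$ its force has $C^k$ norm at most $C_ke^{-cn^{21}}$. The force therefore extends smoothly by zero to $t\ge T$.

At time $t_n$, \eqref{type} shows that $v$ and one of $\pm b_2$ differ from $\frac12M_nV_n\Phi_{w_n}$ by at most $M_n\eps_n$, both uniformly and in total variation. This proves the three limits. It also shows that $|v(t_n)|\ge M_n$ on a set of measure at least $cw_n$. For $n=\lfloor r^{1/21}\rfloor$ we have $w_n^{1/r}\ge c$. Hence $\|v(t_n)\|_{L^r}\ge c\,2^{n^{20}}$, which gives \eqref{lower}.
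\end{proof}

\begin{proof}[Proof of Proposition \ref{stage}]
The system \eqref{els} is symmetric in the two signs, so we may assume \eqref{type} as written. We first follow the given shear through many cycles without a seed, and then add the seed. This separation ensures that the errors $\mathcal E$, which are much larger than the seed, are not amplified in its place.

\emph{Step 1: the background.} Let $\bar z_0=Z_2/M$, which has spectrum in $|\xi|\le2\Lambda\rho$. Since $\beta^2\Gamma<\beta^2/\alpha<\alpha<\alpha N_0$, we may define recursively
\begin{equation}\label{back}
\lambda_j=\frac{\beta\Gamma\,\pa_X\bar z_j^-(0)}{\alpha N_0-\beta^2\Gamma},\qquad
\bar z_{j+1}^\pm=e^{d\kappa_j^\pm\pa_X^2}\bar z_j^\pm+S_1\mathcal E_j^\pm(\bar z_j).
\end{equation}
A subscript $j$ on $\kappa^\pm$, $\mathcal E$, $\mathcal I$ or $\mathsf c$ refers to the cycle with $\lambda=\lambda_j$ and $\bar z=\bar z_j$. We write $\gamma_j=\kappa_j^+$. The coefficient $\kappa^-$ does not depend on $j$.

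Consider the indices with $jd\le n^{-1}\rho^{-2}$. The heat flow is a contraction in all our norms. By induction and \eqref{err}, $\bar z_j$ differs from the heat evolution of $\bar z_0$ by at most $C\rho^4$ in the norm $\|\pa_X\cdot\|_{1,\Lambda}$, and it has spectrum in $|\xi|\le2$. Let $R_j$ be the function $R$ of \eqref{adm} with $\theta=\kappa^-jd\rho^2\le C/n$. By \eqref{type} and Lemma \ref{basic},
\begin{equation}\label{bg}
\|\pa_X(\bar z_j^--R_j)\|_{1,\Lambda}+\|\pa_X\bar z_j^+\|_{1,\Lambda}\le2\eps,\qquad
\|\pa_X(\bar z_j^--R_j)\|_\infty\le C\Lambda\rho\eps ,
\end{equation}
and \eqref{slow} holds. In particular $\bar z_j$ is $\Lambda$-admissible, which closes this induction.

The function $\pa_XR_j$ has nonnegative Fourier coefficients. Its modulus is therefore largest at $X=0$, where its value is $\asymp V\rho$. The choice of $\lambda_j$ gives $\beta\lambda_j>0$ and $\mathsf c_j(0)=\gamma_j$. Together with \eqref{bg}, we obtain
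\begin{equation}\label{cj}
\begin{gathered}
\gamma_j\asymp(V\rho)^2,\qquad\mathsf c_j\le(1+C\Lambda\eps)\gamma_j,\\
\|\mathsf c_j\|_\infty\le C\gamma_j,\qquad\|\pa_X\mathsf c_j\|_\infty\lsa\rho\gamma_j .
\end{gathered}
\end{equation}
This is the only place where $\nu\ne\eta$ is used. Let $j_*$ be the first index with $\sum_{j<j_*}d\gamma_j\ge\Lambda$. Then $j_*d\le C\Lambda(V\rho)^{-2}=Cn^{-2}\rho^{-2}$, so $j_*$ lies in the range considered.

\emph{Step 2: the amplifier.} Put
\[
\mathcal T_j=e^{d\gamma_j\pa_X^2}-d\,\pa_XG\,\mathsf c_j\,G\pa_X,\qquad
a_j=a\prod_{i=j}^{j_*-1}(1+d\gamma_i)^{-1}.
\]
Then $a_{j_*}=a$ and $a_0\le ae^{-\Lambda/2}$. We prove in Appendix \ref{appB} that
\begin{equation}\label{growth}
\|\pa_X\mathcal T_{j-1}\cdots\mathcal T_if\|_1\le C\Lambda\frac{a_j}{a_i}\|f_X\|_1,\qquad0\le i\le j\le j_* .
\end{equation}
This rate is attained by $\Phi_*(X)=\Phi_{w_{n+1}}(w_{n+1}X)$. Indeed, the symbol of $\pa_X^2-\pa_XG^2\pa_X$ is
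\begin{equation}\label{symbol}
\psi^2-(1-\psi^2)\xi^2\le1,
\end{equation}
with equality on the spectrum of $\Phi_*$. Moreover $|\mathsf c_j(X)-\gamma_j|\lsa\rho\gamma_j|X|$, and $G\Phi'$ is a band-limited Schwartz function. Hence
\begin{equation}\label{eig}
\|\pa_X(\mathcal T_j\Phi_*-(1+d\gamma_j)\Phi_*)\|_1\lsa d\gamma_j\rho .
\end{equation}

\emph{Step 3: growth of the seed.} Let $W_0^+=a_0\Phi_*$, $W_0^-=0$ and
\[
W_{j+1}^\pm=e^{d\kappa^\pm_j\pa_X^2}W_j^\pm+d\,\pa_XS_\Lambda\mathcal I_j^\pm(\bar z_j+W_j)
+\mathcal E_j^\pm(\bar z_j+W_j)-\mathcal E_j^\pm(\bar z_j).
\]
We claim that
\begin{equation}\label{claim}
N(W_j)\le a_j/a,\qquad0\le j\le j_* .
\end{equation}
This holds for $j=0$. Suppose that it holds for all $i<j$. By \eqref{bg}, the state $\bar z_i+\varsigma W_i$ is $1$-admissible for every complex $\varsigma$ with $|\varsigma|N(W_i)\le1$. The Schwarz lemma and \eqref{err} give
\begin{equation}\label{Lip}
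\|\pa_X(\mathcal E_i(\bar z_i+W_i)-\mathcal E_i(\bar z_i))\|_1\le2d\rho^6a_i/a .
\end{equation}
By Proposition \ref{p2},
\[
W_{i+1}^+=\mathcal T_iW_i^++d(\pa_XGe_1+e_3),
\]
where $\|e_1\|_1\le C\eps^2\gamma_ia_i$ and $\|\pa_Xe_3\|_1\lsa\rho^{35/16}a_i/a$. We sum this recursion with the help of \eqref{growth} and \eqref{eig}, and find
\begin{equation}\label{shape}
\|\pa_X(W_j^+-a_j\Phi_*)\|_1\le C\Lambda a_j\sum_{i<j}d\gamma_i(\eps^2+\rho^{1/8})\le C\Lambda^2\eps^2a_j .
\end{equation}
Since $S_3G=0$, we also have
\[
\|S_3\pa_XW_j^+\|_1\lsa jd\,\rho^{35/16}a_j/a\le\rho^{3/16}a_j/a .
\]
These two estimates control the first two entries of $N(W_j)$.

For the other two entries, let $\Omega_p=\max_{i\le j}\|\pa_XW_i^-\|_p$. As operators on $L^p$,
\[
\|\pa_X^2e^{t\pa_X^2}S_\Lambda\|\le C\min(\Lambda^2,t^{-1}),\qquad\|\pa_X^2e^{t\pa_X^2}G\|\le Ce^{-t}.
\]
Take $t=id\kappa^-$, multiply by $d$ and sum over $i<j$. The first sum is $\lsa1$, and the second is at most $C(1/\kappa^-+d)$. By \eqref{kap}, we can fix $K$, independently of $n$, so that $C_*$ times the second sum is at most $\frac12$. Proposition \ref{p2} and \eqref{Lip} then give
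\[
\Omega_\infty\lsa\rho^{3/2}a_j/a,\qquad\Omega_1\lsa\rho\,a_j/a,
\]
once the contribution of $f_2$ has been absorbed on the left. This proves \eqref{claim}.

\emph{Step 4: conclusion.} The seed $W_0$ is exponentially small. We can therefore join $\bar z_0$ to $\bar z_0+W_0$ by interpolation in one unit of $\tau$-time. The state $\bar z_{j+1}+W_{j+1}$ differs from \eqref{map}, evaluated at $\bar z_j+W_j$, by $(S_1-1)\mathcal E_j(\bar z_j)$. This is exponentially small, by \eqref{err} with $r=\Lambda$ and Lemma \ref{basic}(3). Proposition \ref{p1} thus joins each state $\bar z_j+W_j$ to the next. The total $\tau$-time is
\[
1+j_*J(\Lambda+1)\lsa\rho^{-2}\delta^{-2}=\rho^{-22}.
\]
This is less than $M$, so the $t$-time is less than $1/M$.

Let $Z_2=M(\bar z_{j_*}+W_{j_*})$ be the final shear. Its $x$-frequencies are at most $2\Lambda_n/w_{n+1}$. By \eqref{bg}, \eqref{claim} and \eqref{shape},
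\begin{multline*}
\|\pa_x(Z_2^+-M_{n+1}V_{n+1}\Phi_{w_{n+1}})\|_{L^1}+\|\pa_xZ_2^-\|_{L^1}\\
\le C\Lambda_n^2\eps_n^2M_{n+1}V_{n+1}+CM_nV_n .
\end{multline*}
Since $M_{n+1}/M_n\ge2^{20n^{19}}$ and $\eps_n=e^{-n^{15}}$, the right side is at most $M_{n+1}\eps_{n+1}$ for large $n$. The final shear is of type $n+1$, with the signs exchanged.
\end{proof}

\appendix

\section{Proof of Lemma \ref{decay}}\label{appA}

There are two large couplings in $L$. The one containing $z_X^+$ produces mainly high frequencies, which $\mu^-$ removes. The one containing $z_X^-$ is of Volterra type, and we absorb it with a weight.

Fix $k\ne0$ and write $\|\cdot\|$ for $\|\cdot\|_{1,r}$. Put $U^0=S_1U^+$, so that $\mu^-U^+=\mu^-U^0$ and $\mu^-\Psi U^+=\mu^-\Psi U^0$. We call a term \emph{small} if its norm is at most $k^2\eps^{1/3}\|U\|_*$. We claim that
\begin{align*}
U^0_\tau&=-k^2(\alpha U^0+\beta\mu^+U^-)-ik(\mu^+R)U^0+\mbox{small},\\
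U^-_\tau&=-k^2(\alpha U^-+\beta\mu^-U^0)+ikR_X\,\mu^-\Psi U^0+\mbox{small}.
\end{align*}
This follows from \eqref{Psi}, \eqref{adm} and the following facts.
\begin{itemize}
\item $\|z^--R\|_{\infty,r}$ and $\|\mu^-z^+\|_{\infty,r}$ are at most $\eps^{1/2}$.
\item $S_1(z_X^+\,\mu^+\Psi U^-)=S_1((S_3z_X^+)\,\mu^+\Psi U^-)$.
\item The commutator of $S_1$ with $\mu^+z^-$ contributes at most $C|k|\rho^{3/4}\|U^+\|$, by Lemma \ref{basic}(4).
\item $\|(\mu^+R)[U^0]\|\le CV\rho^{-1}w_{n+1}\|U^0\|$.
\end{itemize}
In the same way,
\[
\rho^{1/2}U^+_\tau=-(\alpha k^2+ik\mu^+R)\rho^{1/2}U^++\mbox{small},
\]
because $\rho^{1/2}a\le\eps$.

On the period $|X|\le\pi/w_{n+1}$ we have
\[
\sum_j\frac{r^j}{j!}|\pa_X^jR_X|\le\mathsf r(X):=CV\rho(1+\rho|X|)^{-3}.
\]
For a constant $K_0$, define
\[
\varpi(X)=\exp\Big(-K_0\int_0^{|X|}\mathsf r\Big).
\]
Then $e^{-CV}\le\varpi\le1$ and $|\varpi'|\le CV\rho$. Let $\|\cdot\|_\varpi$ be the norm $\|\cdot\|_{1,r}$ taken with respect to the measure $\varpi\,dX$. Since $l\le\rho^{-1/2}$ and $m$ is a probability density with a finite first moment,
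\[
\|\mu^\pm f\|_\varpi+\|m*f\|_\varpi\le2\|f\|_\varpi+CV\rho^{1/2}\|f\|,
\]
and each of the two terms on the left obeys this bound with $\|f\|_\varpi$ in place of $2\|f\|_\varpi$.

Now consider $kR_X\,\mu^-\Psi U^0$. The Leibniz terms in which a derivative falls on $\Psi U^0$ are small, because $\mathsf r\le CV\rho$. In the other terms we replace $\mu^-\Psi U^0$ by $\int_0^Xm*U^0$. By \eqref{Psi}, this costs at most $C|k|V(\rho l+w_{n+1}/\rho)\|U^0\|$, which is small. Fubini's theorem gives
\[
\int\varpi\,\mathsf r\,\Big|\int_0^Xm*U^0\Big|\,dX\le\frac1{K_0}\int\varpi\,|m*U^0|\,dX .
\]
Finally, the imaginary coefficient $ik\mu^+R$ does not affect the modulus of $\pa_X^jU^0$ or $\pa_X^jU^+$, and the terms in which it is differentiated are small.

Let $\mathcal H=\|U^0\|_\varpi+\|U^-\|_\varpi+\rho^{1/2}\|U^+\|$. Then $\mathcal H\le\|U\|_*\le e^{CV}\mathcal H$, and we have shown that
\[
\frac{d\mathcal H}{d\tau}\le-k^2\Big(\alpha-|\beta|-\frac1{K_0}-Ce^{CV}\eps^{1/3}\Big)\mathcal H .
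\]
Here $\alpha-|\beta|=\min(\nu,\eta)>0$. Take $K_0=2/\min(\nu,\eta)$. Since $e^{CV}\eps^{1/3}\to0$ as $n\to\infty$, the lemma follows. \qed

\section{Proof of the estimate (\ref{growth})}\label{appB}

Let $\Pi$ be a smooth multiplier, equal to $1$ for $6\le|\xi|\le9$ and supported in $5\le|\xi|\le10$. On $(1-\Pi)f$ the operators $\mathcal T_j$ act as heat flows, so it suffices to consider $\Pi f$. For functions with spectrum in $4\le|\xi|\le11$, the norms $\|\pa_X\cdot\|_1$ and $\|\cdot\|_{L^1}$ are equivalent. We have
\[
\Pi f=\int f_X(X_0)\,\mathsf k(\cdot-X_0)\,dX_0,
\]
where $\mathsf k$ is the periodized kernel of $\Pi\pa_X^{-1}$. It is therefore enough to bound the $L^1$ norm of $h_j=\mathcal T_{j-1}\cdots\mathcal T_i\,\mathsf k(\cdot-X_0)$.

On the subspace of $L^2$ with spectrum in $4\le|\xi|\le11$, the operator $\mathcal T_j$ is self-adjoint and equal to $1+O(d\gamma_j)$. By \eqref{cj} and \eqref{symbol}, its norm there is at most $1+d\gamma_j(1+C\Lambda\eps)$. Since $\sum_{j<j_*}d\gamma_j\le\Lambda+1$ and $\Lambda^2\eps\le1$, products of these operators have norm at most $Ca_j/a_i$. In particular, $\|h_j\|_{L^2}\le Ca_j/a_i$.

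Now let
\[
\omega(X)=w_{n+1}^{-1}\big(e^{iw_{n+1}(X-X_0)}-1\big),
\]
whose modulus is comparable to the distance from $X$ to $X_0$ on the circle. Multiplication by $\omega$ moves the spectrum by at most $w_{n+1}$. Its commutator with a multiplier is given by a difference quotient of the symbol. Hence
\[
\|\omega h_{j+1}-\mathcal T_j(\omega h_j)\|_{L^2}\le Cd\gamma_j\|h_j\|_{L^2},
\]
and summation gives $\|\omega h_j\|_{L^2}\le C\Lambda a_j/a_i$. By the Cauchy--Schwarz inequality,
\[
\|h_j\|_{L^1}\le C\big(\|h_j\|_{L^2}+\|\omega h_j\|_{L^2}\big)\le C\Lambda\frac{a_j}{a_i}.
\]
This proves \eqref{growth}. \qed

\end{document}
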